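\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsfonts,amsthm,indentfirst}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\ve}{\varepsilon}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cD}{\mathcal D}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\def\p{\partial}

\begin{document}

\title[Hypersurface metrics and positive Ricci curvature]{Prescribed hypersurface metrics in \\ manifolds of positive Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If a closed manifold admits positive Ricci curvature, then every metric on a two-sided closed hypersurface extends to the whole manifold with positive Ricci curvature. The same is true for scalar curvature. We deduce this from a smooth Nash--Kuiper theorem, in which the ambient metric is changed by a uniformly small amount with an arbitrarily small loss of Ricci curvature.
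\end{abstract}

\maketitle

Let $(\Sigma^{n-1},\gamma)$ be a closed hyperbolic manifold with $n\ge4$. It cannot be a hypersurface in a manifold of nonnegative sectional curvature, because two of its principal curvatures would have nonnegative product, contrary to the Gauss equation. Ricci and scalar curvature impose no such local restriction. Whether $(\Sigma,\gamma)$ lies in a closed manifold on which one of these is positive is a global problem. If $\Sigma$ is to separate, it is a problem about pairs of fill-ins.

Let $\Sigma^{n-1}$ now be any closed manifold, with a metric $\gamma$ and a function $H$. Throughout, $n\ge3$, and manifolds, metrics and embeddings are smooth. A fill-in of $(\Sigma,\gamma,H)$ is a compact Riemannian $n$-manifold whose boundary is $(\Sigma,\gamma)$ and has outward mean curvature $H$. Gromov \cite{Gromov19} asked whether fill-ins of positive scalar curvature always exist if $H$ is left free. Shi, Wang and Wei proved that they do, and Wang and Zhu recently did the same for Ricci curvature.

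\begin{thm}[Shi-Wang-Wei \cite{SWW}, Wang-Zhu \cite{WZ}] \label{thm-known}
Every metric on the boundary of a compact connected manifold with nonempty boundary extends to the interior with positive scalar curvature, and even with positive Ricci curvature.
\end{thm}

The mean curvature, on the other hand, is constrained. From the scalar curvature case of Theorem \ref{thm-known}, Miao \cite{Miao21} deduced that $\min_\Sigma H$ is bounded above among fill-ins of $(\Sigma,\gamma)$ with nonnegative scalar curvature (NNSC). Upper bounds for $\int_\Sigma H$ are known when $H$ is bounded below \cite{Baer1,FHH,WW}, and fail otherwise \cite{Baer2,ZWang}.

The fill-ins constructed for Theorem \ref{thm-known} have $H<0$. Thus two of them never satisfy the gluing condition $H_1+H_2\ge0$ of \cite{Miao02}. Miao \cite[Question 2]{Miao21} asked if an NNSC fill-in with $H>0$ always exists. For spin fill-ins, Cecchini, Hirsch and Zeidler \cite{CHZ} showed that the answer is no. A closed manifold, however, only requires the mean curvatures of its two halves to match. This suggests the two-sided form of Gromov's question.

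\vspace{.2cm}

\noindent {\bf Question 1.}
{\sl Let $\Sigma$ be a hypersurface in a closed manifold $M$ which admits positive scalar, or positive Ricci, curvature. Which metrics on $\Sigma$ extend to such a metric on $M$?}

\vspace{.2cm}

We show that they all do.

\begin{thm} \label{thm-closed}
Let $\Sigma$ be a two-sided closed hypersurface in a closed manifold $M^n$. If $M$ admits a metric of positive Ricci curvature, then every metric on $\Sigma$ is induced by a metric of positive Ricci curvature on $M$. The same holds with scalar curvature in place of Ricci curvature.
\end{thm}

This comes from an approximation theorem. An embedding $f_0:(\Sigma,\gamma)\to(M,g_0)$ is strictly short if $f_0^*g_0<\gamma$. Nash \cite{Nash54} and Kuiper \cite{Kuiper} approximated such maps by isometric embeddings of class $C^1$. We obtain smooth ones, at the price of a small change in $g_0$.

\begin{thm} \label{thm-main}
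Let $(M^n,g_0)$ be a Riemannian manifold without boundary, let $(\Sigma^{n-1},\gamma)$ be closed, and let $f_0:\Sigma\to M$ be a strictly short two-sided embedding. Given $\ve>0$ and an open set $U\supset f_0(\Sigma)$, there are a metric $g$ on $M$ and an embedding $f:\Sigma\to U$ such that $f^*g=\gamma$ and
\begin{enumerate}
\item[(a)] $f$ is isotopic to $f_0$ in $U$, and $\mathrm{dist}_{g_0}(f,f_0)<\ve$;
\item[(b)] $g-g_0$ has compact support in $U$, and $|g-g_0|_{g_0}<\ve$;
\item[(c)] $\Ric(g)>\Ric(g_0)-\ve g_0$.
\end{enumerate}
\end{thm}

For example, any embedding of $\Sigma$ in $\R^n$ can be shrunk to a strictly short embedding in the unit sphere $S^n$. Hence every closed orientable Riemannian surface embeds isometrically in a $3$-sphere which has $\Ric\ge2$ and is as close to the unit sphere in $C^0$ as we please. Applications to fill-ins and to quasi-local mass are given in Theorems \ref{thm-pair} and \ref{thm-mass}.

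\begin{proof}[Proof of Theorem \ref{thm-closed}, assuming Theorem \ref{thm-main}]
Scale down a metric $g_0$ of positive Ricci (or scalar) curvature until the inclusion $f_0$ is strictly short. For small $\ve$, (b) and (c) show that $g$ has the same curvature property. By (a) and isotopy extension, $f=\Phi\circ f_0$ for a diffeomorphism $\Phi$ of $M$. Then $\Phi^*g$ induces $\gamma$.
\end{proof}

As in \cite{Nash54,Kuiper}, we prove Theorem \ref{thm-main} by corrugating $\Sigma$ so as to add one term $dx^2$ at a time to its metric. Each time we remove the error exactly by changing the ambient metric, so finitely many steps suffice. The difficulty is that a corrugation of wavelength $r$ leaves an error of order $r$, whose removal creates curvature of order $1/r$. A conformal factor which is concave across $\Sigma$ gains Ricci curvature of this order, as in Perelman's gluing \cite{Perelman}, but we can only afford a small coefficient. So the error must have a small coefficient too.

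For a zigzag with sharp creases, the relevant error vanishes if the second fundamental form of $\Sigma$ is proportional to the Hessian of $x$. This is the mirror condition familiar from folding paper along a curve \cite{FT}. Lemma \ref{lem-prepare} arranges it approximately by a convex integration in the sense of Gromov \cite{Gromov86}. Lemma \ref{lem-cell} then rounds the creases at a logarithmically slow rate, a standard device in curvature constructions (see \cite{BH} for instance). For scalar curvature, related constructions appear in \cite{ART}, where the metric is corrugated, in \cite{ZWang}, where a boundary is bent at high frequency, and in \cite{KX}, where submanifolds of codimension two are shrunk.

\vspace{.2cm}

Fix $g_0,f_0,U,\ve$ as in Theorem \ref{thm-main}. We may assume $\overline U$ is compact. Put $T=\Ric(g_0)-\ve g_0$, and call a pair $(g,f)$ \emph{admissible} if it satisfies (a)--(c). Call $(g,f,z)$ an \emph{admissible triple} if, in addition, $z\in C_c^\infty(U)$ satisfies $z=0$ and $dz\ne0$ along $f(\Sigma)$, and
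\be \label{eq-reserve}
\Ric(g)-2n\left(|\nabla^2z|_g+|dz|_g^2\right)g>T,\qquad |e^{-2|z|}g-g_0|_{g_0}<\ve .
\ee
Since $f(\Sigma)$ is two-sided, every admissible pair is part of an admissible triple: cut off a signed distance function and multiply it by a small constant. We write $\nu=\nabla z/|\nabla z|$ along $f(\Sigma)$, and $A(v,w)=g(\nabla_vw,\nu)$ for the second fundamental form.

For a symmetric $2$-tensor $Q$, let $P(Q)=(n-2)Q+(\mathrm{tr}\,Q)g$. Then
\be \label{eq-conformal}
\Ric(e^{-2u}g)=\Ric(g)+P(\nabla^2u)+(n-2)(du^2-|du|^2g).
\ee
Always $P(Q)\ge-2n|Q|g$, while $P(Q)\ge|Q|g$ if $Q\ge0$. Products of $1$-forms are symmetric products. A family of tensors depending on a small $r>0$ is $O_r(r^k)$ if, for each $j\ge0$, its $j$-th derivatives are $O(r^{k-j})$. For differences of maps this is understood in fixed charts.

Errors of order $r^2$ are easy to remove.

\begin{lem} \label{lem-small}
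Let $(g,f,z)$ be admissible. Suppose $f_r=f+O_r(r^2)$ and $g_r=g+O_r(r^2)$, with $g_r=g$ outside an $O(r)$-neighborhood of $f(\Sigma)$. Let $\gamma_r=f_r^*g_r+O_r(r^2)$. For small $r$ there are admissible triples $(g_r',f_r,z_r)$ with
$$ f_r^*g_r'=\gamma_r,\qquad \|g_r'-g\|_{C^1}+\|z_r-z\|_{C^1}=O(r). $$
On any open set where $\gamma_r=f_r^*g_r$, the second fundamental form of $f_r$ is the same for $g_r'$ as for $g_r$.
\end{lem}

\begin{proof}
Let $\pi$ be the projection of a tubular neighborhood of $f(\Sigma)$ to $\Sigma$, and let $\pi_r=(\pi\circ f_r)^{-1}\circ\pi$. Then $\pi_r\circ f_r=\mathrm{id}$ and $\pi_r=\pi+O_r(r^2)$. Take a cutoff $\chi_r=O_r(1)$ which is $1$ within distance $r$ of $f(\Sigma)$ and $0$ beyond distance $2r$. Set
$$ \bar g=g_r+\chi_r\,\pi_r^*(\gamma_r-f_r^*g_r),\qquad z_r=z-\chi_r\,\pi_r^*(z\circ f_r). $$
Then $f_r^*\bar g=\gamma_r$ and $z_r\circ f_r=0$. Both $\bar g-g$ and $z_r-z$ are $O_r(r^2)$, and are supported in a layer of width $O(r)$ about $f(\Sigma)$. In this layer $\Ric(\bar g)$ and $\nabla^2z_r$ are bounded, $|z_r|\le Cr$ and $|dz_r|\ge c>0$.

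For a constant $\Lambda>0$, let $u=\Lambda r(\sqrt{z_r^2+r^2}-r)$ and $g_r'=e^{-2u}\bar g$. The function $u$ has compact support in $U$, is $O(\Lambda r)$ in $C^1$, and vanishes together with $du$ on $f_r(\Sigma)$. Moreover,
$$ \nabla^2_{\bar g}u=\Lambda r^3(z_r^2+r^2)^{-3/2}dz_r^2+O(\Lambda r). $$
The first term is nonnegative, and has norm at least $c\Lambda$ in the layer. Fix $\Lambda$ large and let $r\to0$. By \eqref{eq-conformal}, $(g_r',z_r)$ satisfies \eqref{eq-reserve} in the layer. Elsewhere the loss is $O(r)$, so the strict inequalities \eqref{eq-reserve} persist. The remaining claims are clear from the formulas.
\end{proof}

The next lemma provides the mirror condition.

\begin{lem} \label{lem-prepare}
Let $(g',f')$ be an admissible pair, let $x_1$ be a Morse function on $\Sigma$, and let $\gamma'=f'^*g'+dx_1^2$. There are an admissible triple $(g_1,f_1,z_1)$ and a smooth function $a:\Sigma\to[0,1]$, vanishing near the critical points of $x_1$, with the following property.

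For every $\eta>0$ there are an admissible triple $(g,f,z)$ and functions $x,t$ on $\Sigma$ such that $(g,f,z,x)$ is $\eta$-close to $(g_1,f_1,z_1,x_1)$ in $C^1$, $|t|<\eta$, $a=1$ on the support of $t$, and
\be \label{eq-mirror}
f^*g=\gamma'-a^2dx^2,\qquad |A-tB|_{\gamma'}<\eta,\quad\text{where } B=\nabla^2_{\gamma'}x .
\ee
\end{lem}

\begin{proof}
At the image of each critical point of $x_1$, take $g'$-normal coordinates $(y,y_n)$ with $y_n=0$ tangent to $f'(\Sigma)$. Using $y$ as coordinates on $\Sigma$, write $f'(y)=(y,\varphi(y))$. Let $\chi$ be a cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define
$$ a=1-\chi(|y|/r),\qquad \gamma_r=\gamma'-a^2dx_1^2,\qquad f_r=\big(y,(1-\chi(|y|/3r))\varphi\big), $$
$$ g_r=g'+\chi(|(y,y_n)|/3r)\,(\gamma_r+dy_n^2-g'), $$
with $a=1$, $f_r=f'$ and $g_r=g'$ away from these charts. Now $\varphi$, $dx_1^2$, and the deviations of $g'$ and $f'^*g'$ from the Euclidean metrics, vanish to second order at the origin. So Lemma \ref{lem-small} applies. On $\{|y|<3r\}$ the map $f_r$ is totally geodesic for $g_r$ and induces $\gamma_r$. Fixing a small $r$, we obtain an admissible triple $(g_1,f_1,z_1)$ with $f_1^*g_1=\gamma'-a^2dx_1^2$, whose second fundamental form $A_1$ is supported in the interior $\Sigma_1$ of $\{a=1\}$.

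By a partition of unity and polarization, $A_1=\sum_{k=1}^N c_k\,d\ell_k^2$ for smooth functions $c_k,\ell_k$, with $c_k$ supported in $\Sigma_1$. Let $\chi_1\in C_c^\infty(\Sigma_1)$ equal $1$ on these supports. We start from $(g,f,z,x,t)=(g_1,f_1,z_1,x_1,0)$, for which $A-tB=A_1$, and remove the terms $c\,d\ell^2=c_k\,d\ell_k^2$ one at a time. Given the current data, a constant $K>0$ and a new small $r$, let
$$ \psi=-r^2K\chi_1\cos\frac{\ell}{r},\qquad w=-r^2\Big(tK\chi_1\cos\frac{\ell}{r}+\frac c4\cos\frac{2\ell}{r}\Big), $$
$$ x_r=x+\psi,\qquad t_r=t+\frac{2c}{K}\cos\frac{\ell}{r},\qquad f_r=\exp_f\big(w\nu-\psi\,df(\nabla^{f^*g}x)\big). $$
Then $f_r^*g=f^*g-2\,d\psi\,dx+O_r(r^2)$. As $a=1$ on the support of $\psi$, this differs from $\gamma_r=\gamma'-a^2dx_r^2$ by $O_r(r^2)$. Lemma \ref{lem-small}, with $g_r=g$, gives an admissible triple inducing $\gamma_r$. The Christoffel symbols and the unit normal change by $O(r)$, so the new tensors are
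\begin{align*}
A_r&=A+\Big(tK\chi_1\cos\frac{\ell}{r}+c\cos\frac{2\ell}{r}\Big)d\ell^2+O(r),\\
B_r&=B+K\chi_1\cos\frac{\ell}{r}\,d\ell^2+O(r).
\end{align*}
Since $2\cos^2s=1+\cos2s$, it follows that
$$ A_r-t_rB_r=A-tB-c\,d\ell^2-\frac{2c}{K}\cos\frac{\ell}{r}\,B+O(r). $$
Choose $K$ large and then $r$ small. The last two terms, the change of $t$ in $C^0$, and the change of $(g,f,z,x)$ in $C^1$ are then as small as we wish. After $N$ steps the lemma is proved.
\end{proof}

We now construct the profile of the corrugation. Given $E,J>0$, $\theta\in[0,\pi/2)$ and $\mu\in(0,1)$, give the $(X,Z)$-plane the flat metric
\be \label{eq-plane}
G=d\xi^2+d\zeta^2,\qquad \xi=EX\cos\theta,\quad \zeta=(2\mu-1)EX\sin\theta+JZ .
\ee
The \emph{zigzag} with these parameters is the polygonal line with vertices $v_j$, $j\in\mathbb Z$, where $v_{2j}$ is the point $(X,Z)=(j,0)$, $X(v_{2j+1})=j+\mu$, and $v_{j+1}-v_j$ has direction $(\cos\theta,(-1)^j\sin\theta)$ in the coordinates $(\xi,\zeta)$. One period has length $E$.

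We write $D^2$ for the Hessian on this plane. If a symmetric form $Q$ on the plane has $G$-eigenvalues $q_1\le q_2$, let
$$ \fp(Q)=q_1+q_2+(n-2)\min(q_1,0). $$
This is the least eigenvalue of $P(Q)$ when $Q$ is extended by zero to the orthogonal sum $\R^2\oplus\R^{n-2}$. In particular $\fp(Q+Q')\ge\fp(Q)+\fp(Q')$.

\begin{lem} \label{lem-cell}
Let the parameters $(E,J,\theta,\mu)$ range over a compact set. There are constants $c,L>0$ such that, for each small $\delta>0$, there exist a number $E_\delta$ and functions $\Gamma(X)$, $\sigma(X)$, $S(X,Z)$, $W(X,Z)$, all $1$-periodic in $X$ and smooth in the variables and parameters, with these properties.
\begin{enumerate}
\item[(i)] $|\Gamma|<L/2$ and $|\p_X+\Gamma'\p_Z|_G=E_\delta(1+\sigma')$. As $\delta\to0$, $E_\delta\to E$ smoothly in the parameters. If $\theta=0$, then $\Gamma=\sigma=S=0$ and $E_\delta=E$.
\item[(ii)] On the graph $Z=\Gamma(X)$ we have $S=\sigma$ and $W=0$. On $\{|Z|\ge L\}$ we have $S=0$, and $W-\sqrt{Z^2+1}$ equals a single constant.
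\item[(iii)] On $\{|Z|\le L\}$ we have $\fp(D^2W)\ge c$ and $|D^2S|\le o(1)\,\fp(D^2W)$, where $o(1)\to0$ uniformly as $\delta\to0$.
\end{enumerate}
\end{lem}

\begin{proof}
All constants below are independent of $\delta$ and of the parameters. Auxiliary cutoffs are chosen independently of $\delta$, smoothly in the parameters, and compatibly with the translation $X\mapsto X+1$.

\emph{The curve.} Fix a smooth nondecreasing function $\chi$ which is $0$ on $(-\infty,-2]$ and $1$ on $[-1,\infty)$. For $\rho>0$ let
$$ \beta(\rho)=\chi(\delta\log\rho)^6,\qquad b(\rho)=\int_0^1\beta(s\rho)\,ds,\qquad \alpha=\arcsin(b\sin\theta). $$
These functions are nondecreasing and vanish near $0$. We have $b\le\beta\le1$ and $(\rho b)'=\beta$. Thus $\rho-\rho b$ lies in $[0,e^{-1/\delta}]$, and is constant for $\rho\ge e^{-1/\delta}$. Let $\cD=\rho\,\frac{d}{d\rho}$. For $i=1,2,3$ we have $|\cD^i\beta|\le C\delta\sqrt\beta$, so $|\cD^ib|\le C\delta\sqrt b$ by the Cauchy--Schwarz inequality. Hence
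\be \label{eq-alpha}
\alpha\le Cb\sin\theta,\qquad |\cD^i\alpha|\le C\delta\sqrt b\,\sin\theta\quad(i=1,2,3).
\ee

Let $\rho_j$ be the distance from $v_j$, let $\lambda_j=(-1)^{j+1}$, and set
$$ Y_j=\zeta-\zeta(v_j)+\lambda_j\,\rho_j\,b(\rho_j)\sin\theta . $$
For a small constant $d>0$, take a partition of unity $\chi_j(X)$ such that $\chi_j$ is supported between $X(v_{j-1})$ and $X(v_{j+1})$, and equals $1$ where $|\xi-\xi(v_j)|\le3d$. Put $Y=\sum\chi_jY_j$. As $\p_\zeta Y\ge1-\sin\theta$, the zero set of $Y$ is a smooth graph $Z=\Gamma(X)$. It passes through the vertices. If $b$ were replaced by $1$, the zero set would be the zigzag. So as $\delta\to0$ the graph converges to the zigzag uniformly, and smoothly away from the vertices.

Let $E_\delta$ be the length of one period of the graph. Define $\sigma$ by requiring $E_\delta(X+\sigma(X))$ to be the signed arclength from $v_0$. Within distance $3d$ of $v_j$, the graph is given in the coordinates $(\xi,\zeta)$ by
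$$ v_j+\big(\pm\rho\cos\alpha(\rho),\,-\lambda_j\rho\sin\alpha(\rho)\big), $$
and has length element $\sqrt{1+(\cD\alpha)^2}\,d\rho$. Here $\cD\alpha=\cD b\,\sin\theta/\cos\alpha$ tends to $0$ uniformly, as does each of its $\theta$-derivatives. Therefore $E_\delta\to E$ smoothly in the parameters. Also $\sigma\to0$ uniformly, and smoothly away from the points $X(v_j)$.

Let $D_j=\{\rho_j<2d\}$. Choose $L_0$ so that these discs and the graph lie in $\{|Z|<L_0/2\}$, and put $L=4L_0$. For $|Z|\ge L_0$ we have $0<Y/Z\le C_1$. Replace $Y$ by $(1-\tilde\chi)Y+\tilde\chi C_1Z$, where $\tilde\chi$ is a function of $|Z|$ increasing from $0$ at $L_0$ to $1$ at $2L_0$. This keeps $\p_ZY\ge c$. On $\{|Z|\le L\}$, $Y$ and $dY$ are bounded, and so is $D^2Y$ outside the discs. In $D_j$ we have $|Y|\le2\rho_j$, and $\lambda_jD^2Y$ has eigenvalues $\beta'(\rho_j)\sin\theta$ and $\beta(\rho_j)\sin\theta/\rho_j$, both at most $C/\rho_j$. Consequently $|Y||D^2Y|\le C$ on $\{|Z|\le L\}$, and
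\be \label{eq-convex}
\lambda_jD^2Y\ge0,\qquad |D^2Y|\ge\frac{b(\rho_j)\sin\theta}{\rho_j}\qquad\text{in }D_j .
\ee

\emph{The function $S$.} In $D_j$, the signed arclength from $v_j$ along the graph equals $(\xi-\xi(v_j))\,k(\rho_j)$, where
$$ k(\rho)=\frac1{\cos\alpha(\rho)}\int_0^1\sqrt{1+(\cD\alpha)^2(s\rho)}\,ds . $$
Note that $k=1$ near $0$. Thus $\sigma$ is the restriction to the graph of the smooth function
$$ S_j=\sigma(X(v_j))+(\xi-\xi(v_j))\Big(\frac{k(\rho_j)}{E_\delta}-\frac1{E\cos\theta}\Big). $$
Each term of $\cD k$ and $\cD^2k$ is controlled by a product of two of $\alpha,\cD\alpha,\cD^2\alpha,\cD^3\alpha$, at least one of them differentiated, taken at radii at most $\rho$. By \eqref{eq-alpha}, \eqref{eq-convex} and the monotonicity of $b$,
$$ |D^2S_j|\le C\,\frac{|\cD k|+|\cD^2k|}{\rho_j}\le C\delta\,\frac{b(\rho_j)\sin^2\theta}{\rho_j}\le C\delta\,|D^2Y|\qquad\text{in }D_j . $$
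Moreover $S_j\to0$ in $C^2$ on $\{d\le\rho_j\le2d\}$.

Take cutoffs $\varphi_j$ supported in $D_j$ and equal to $1$ on $\{\rho_j\le d\}$. Take $\varphi_*$ equal to $1-\sum\varphi_j$ near the zigzag, and supported in $\{|Z|<L_0\}$ away from the lines $X=X(v_j)$. Then $S=\sum\varphi_jS_j+\varphi_*\sigma(X)$ has the properties required in (i) and (ii), and
\be \label{eq-S}
|D^2S|\le o(1)\,(1+|D^2Y|).
\ee

\emph{The function $W$.} Let $\lambda$ be a smooth function, supported in $\{|Z|<L_0\}$, with $|\lambda|\le1$ and $\lambda=\lambda_j$ on $D_j$. For a large constant $\Lambda$ and an odd integer $l\ge2\Lambda$, define an even function $\phi$ by
$$ \phi(0)=0,\qquad \phi'(y)=\Lambda y+(4\Lambda y)^l . $$
Then $\phi''\ge\Lambda$. If $|\phi'(y)|\ge\frac12$, the second summand is at least as large as the first in absolute value, as one sees from the cases $4\Lambda|y|\le1$ and $4\Lambda|y|\ge1$. So
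\be \label{eq-phi}
|y|\,\phi''(y)\ge\Lambda|\phi'(y)|\qquad\text{whenever } |\phi'(y)|\ge\tfrac12 .
\ee
Let $W_0=\lambda Y+\phi(Y)$, which vanishes on the graph. On $\{|Z|\le3L_0\}$,
$$ D^2W_0=\phi''(Y)\,dY^2+(\lambda+\phi'(Y))\,D^2Y+O(1), $$
with the last term independent of $\Lambda$.

Where $|\phi'(Y)|\le\frac12$, the middle term is bounded outside the discs. Inside them, by \eqref{eq-convex}, it is nonnegative with norm at least $\frac12|D^2Y|$. Where $|\phi'(Y)|\ge\frac12$, both the middle term and $|D^2Y|$ are at most $3|\phi'||D^2Y|$ in norm, and \eqref{eq-phi} gives
$$ |\phi'||D^2Y|\le\Lambda^{-1}\phi''\,|Y||D^2Y|\le C\Lambda^{-1}\phi''. $$
Since $|dY|\ge c$, we can fix $\Lambda$ so that in both cases
\be \label{eq-W}
\fp(D^2W_0)\ge1+\tfrac12|D^2Y|\qquad\text{on }\{|Z|\le3L_0\}.
\ee
For $|Z|\ge2L_0$ we have $W_0=\phi(C_1Z)$. Modify this function for $|Z|\ge3L_0$, keeping it even with positive second derivative, so that it equals $C_2\sqrt{Z^2+1}$ plus a constant for $|Z|\ge L$. This is possible if $C_2$ is large. Then $W=W_0/C_2$ satisfies (ii), and (iii) follows from \eqref{eq-S} and \eqref{eq-W}.
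\end{proof}

We can now carry out one step of the iteration with no error left over.

\begin{prop} \label{prop-step}
If $(g',f')$ is admissible and $x_1$ is a Morse function on $\Sigma$, then some admissible pair induces $\gamma'=f'^*g'+dx_1^2$.
\end{prop}

\begin{proof}
We shall choose $\eta$, $\delta$ and $r$ small, in this order. Take $a$ and $(g,f,z,x,t)$ from Lemma \ref{lem-prepare}. Fix a cutoff $\chi_1$ on $\Sigma$, independent of $\eta$, which is $1$ near the support of $a$ and $0$ near the critical points of $x_1$. For small $\eta$, $|dx|$ is bounded away from zero on the support of $\chi_1$.

\emph{Coordinates.} Identify $\Sigma$ with $f(\Sigma)$, and let $N=\nu+t\,\nabla^{\gamma'}x$. Choose a tubular projection $\pi$ onto $\Sigma$ whose fibers are tangent to $N$ along $\Sigma$. Then $(\pi,z)$ identifies a neighborhood of $\Sigma$ in $U$ with a collar $\Sigma\times(-z_0,z_0)$. Along $\Sigma$ we have $\p_z=N/|dz|$. Tensors on $\Sigma$, including $x$ and the function $|dz|$, are extended to the collar by $\pi^*$. Let $\chi_0(z)$ be a cutoff supported in the collar and equal to $1$ near $\Sigma$.

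Where $dx\ne0$, put
$$ E=|dx|_{\gamma'}^{-1},\qquad V=E^2\,\nabla^{\gamma'}x,\qquad q=\gamma'-E^2dx^2 . $$
By \eqref{eq-mirror}, $V$ and $\p_z$ are $g$-orthogonal to $\ker dx\subset T\Sigma$, and $g(V,V)=E^2-a^2$. The Lie derivative of $a^2dx^2$ along any vector field vanishes on $\ker dx$. Hence
\be \label{eq-Lie}
\mathcal L_V\gamma'=2E^2B,\qquad \mathcal L_{\p_z}g=\frac2{|dz|}(tB-A)\qquad\text{on }\ker dx\subset T\Sigma .
\ee
Along $\Sigma$ we have $g=q+G(dx,dz)$, where $G$ is the quadratic form given by the Gram matrix of $V$ and $\p_z$. Let $J=|\p_z|_g$ and $\tau=g(V,\p_z)/J$. Since $\tau=0$ where $t=0$, we have $a\tau=\tau$. Therefore $G$ is the metric \eqref{eq-plane} with
$$ \sin\theta=\frac{a\sqrt{1+\tau^2}}{E},\qquad 2\mu-1=\frac{\tau}{\sqrt{1+\tau^2}} . $$
Here $\sin\theta<1$ because $\det G=J^2(E^2-a^2-\tau^2)>0$. These parameters are smooth functions of $p\in\Sigma$. On the support of $\chi_1$, they stay in one compact set for all small $\eta$.

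Lemma \ref{lem-cell} thus yields $\Gamma(p,X)$, $\sigma(p,X)$, $S(p,X,Z)$, $W(p,X,Z)$ and $E_\delta(p)$, with $c$ and $L$ independent of $\eta$. The functions $\Gamma,\sigma,S$ and $E/E_\delta-1$ vanish where $a=0$, and we extend them by zero to all of $\Sigma$. We replace $W$ by $\chi_1W+(1-\chi_1)(\sqrt{Z^2+1}-1)$. This preserves (ii), with a constant now depending on $p$. Let
$$ \hat g=g+\chi_0\,(E^2/E_\delta^2-1)\,G(dx,dz). $$
As $\delta\to0$, $\hat g\to g$ in $C^2$, so $(\hat g,f,z)$ is admissible for small $\delta$. Regard $D^2W$ as a form on $T_pM$ by substituting $dx,dz$ for $dX,dZ$. By (iii), the least eigenvalue $\hat\fp$ of $P(D^2W)$, computed with $\hat g$, satisfies
\be \label{eq-gain}
\hat\fp\ge c_1,\qquad |D^2S|\le o(1)\,\hat\fp\qquad\text{for }|Z|\le L,
\ee
where $c_1>0$ is independent of $\eta$ and of the small $\delta$.

\emph{The corrugation.} From now on substitute $X=x/r$ and $Z=z/r$. Define an embedding $F$ of $\Sigma$ in the collar, and a map $\Psi:\Sigma\to\Sigma$, by
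$$ F(p)=(p,\,r\Gamma),\qquad \Psi(p)=\exp^{\gamma'}_p(r\sigma V). $$
We have $d\Psi=I+\sigma_X\,V\otimes dx+O(r)$ and $1+\sigma_X>0$. So for small $r$, $\Psi$ is a local diffeomorphism homotopic to the identity, and hence a diffeomorphism. Multiplying $\Gamma$ and $\sigma$ by $s\in[0,1]$ shows that $F\circ\Psi^{-1}$ is isotopic to $f$ in $U$. It converges uniformly to $f$ as $r\to0$.

Both $\Psi^*\gamma'$ and $F^*\hat g$ are smooth functions of $(p,X,r)$, periodic in $X$, evaluated at $X=x/r$. Expand them in $r$ with $X$ fixed. By (i), both have leading term $q+E^2(1+\sigma_X)^2dx^2$. On $\ker dx$, their coefficients of $r$ are $\sigma\mathcal L_V\gamma'$ and $\Gamma\mathcal L_{\p_z}g$ respectively. Indeed, the terms involving derivatives of $\sigma$ and $\Gamma$ in $p$ drop out, because $V$ and $\p_z$ are orthogonal to $\ker dx$. A symmetric form vanishing on $\ker dx$ is divisible by $dx$. So \eqref{eq-Lie} gives
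\be \label{eq-error}
\Psi^*\gamma'-F^*\hat g=r\Big(2E^2\sigma B+\frac{2\Gamma}{|dz|}(A-tB)+dx\cdot\omega\Big)+e_r .
\ee
Here $e_r=O_r(r^2)$, and $\omega(p,X)$ is a smooth periodic family of $1$-forms on $\Sigma$, supported in the support of $a$. Write $\omega=\bar\omega(p)+\p_X\Theta(p,X)$, where $\bar\omega$ is the mean of $\omega$ over a period and $\Theta(p,0)=0$. Then $\Theta$ is periodic.

\emph{The ambient metric.} Let $\kappa(Z)$ be a cutoff supported in $(-L,L)$ and equal to $1$ on $[-L/2,L/2]$. Define
\begin{align*}
h&=2E^2S\,B+\frac{2Z\kappa}{|dz|}(A-tB)+dx\cdot\p_X(\kappa\Theta)+dz\cdot\p_Z(\kappa\Theta),\\
\bar g&=\hat g+rh+r\chi_0\,dx\cdot\bar\omega+\kappa\,e_r,\\
u&=\sqrt{z^2+r^2}-r+r\chi_0\big(W-\sqrt{Z^2+1}+1\big),
\end{align*}
where the terms supported in the collar are extended by zero. By \eqref{eq-error} and (ii), $F^*\bar g=\Psi^*\gamma'$. In the layer $\Sigma\times[-Lr,Lr]$ we have $u=rW$, so $u\circ F=0$. Hence $\tilde g=e^{-2u}\bar g$ satisfies
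$$ (F\circ\Psi^{-1})^*\tilde g=\gamma'. $$
As $r\to0$, $\tilde g\to e^{-2|z|}\hat g$ uniformly, so (b) follows from \eqref{eq-reserve}. It remains to prove $\Ric(\tilde g)>T$.

Outside the layer, $\bar g-\hat g$ and $u-\sqrt{z^2+r^2}$ are $O(r)$ in $C^2$. Thus $|du|\le|dz|_{\hat g}+O(r)$, and $\nabla^2_{\bar g}u$ is the sum of a nonnegative multiple of $dz^2$ and a tensor of norm at most $|\nabla^2z|_{\hat g}+O(r)$. By \eqref{eq-conformal}, and \eqref{eq-reserve} for $\hat g$, we get $\Ric(\tilde g)>T$ there when $r$ is small.

In the layer, the first derivatives of $\bar g$ and $u$ are bounded. Their only unbounded second derivatives arise from differentiating $rh$ and $rW$ twice in $(X,Z)$. The Ricci tensor is linear in the second derivatives of the metric, so
\be \label{eq-layer}
\Ric(\tilde g)=r^{-1}\big(\mathcal Rh+P(D^2W)\big)+O(1).
\ee
Here $\mathcal R$ is the linearized Ricci operator of the flat space $(T_pM,\hat g)$. It acts on $h(p,\cdot,\cdot)$, viewed as a tensor field on that space through the linear functions $X=dx$ and $Z=dz$. The last two terms of $h$ form the symmetrized derivative of the $1$-form $\kappa\Theta$ on this space, and so are annihilated by $\mathcal R$. By \eqref{eq-mirror},
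$$ |\mathcal Rh|\le C\big(\sup|B|\cdot|D^2S|+\eta\big), $$
with $C$ independent of $\eta$ and of the small $\delta$.

Fix $\eta$ so small that $C\eta<c_1/4$. This determines $B$. By \eqref{eq-gain}, we can next fix $\delta$ so that $C\sup|B|\cdot|D^2S|\le\hat\fp/4$. Then \eqref{eq-layer} gives $\Ric(\tilde g)\ge(c_1/2r-O(1))\,\hat g$ in the layer, which exceeds $T$ for small $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
By Nash's theorem \cite{Nash56}, $(\Sigma,\gamma-f_0^*g_0)$ has a smooth isometric embedding in a Euclidean space. That is, $\gamma-f_0^*g_0=\sum_{k=1}^N dy_k^2$ for smooth functions $y_k$. Approximate each $y_k$ in $C^3$ by a Morse function $x_k$. The tensor $\sum(dy_k^2-dx_k^2)$ is then $C^2$-small. Extend it to $U$ with a fixed projection and cutoff, and add it to $g_0$. Together with $f_0$, this gives an admissible pair inducing $\gamma-\sum dx_k^2$. Applying Proposition \ref{prop-step} $N$ times, we reach an admissible pair inducing $\gamma$.
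\end{proof}

Returning to fill-ins, we see that any metric on an oriented boundary has two fill-ins which fit together.

\begin{thm} \label{thm-pair}
Suppose $\Sigma^{n-1}$ is connected and bounds a compact orientable manifold. For every metric $\gamma$ on $\Sigma$ there is a function $H$ such that both $(\Sigma,\gamma,H)$ and $(\Sigma,\gamma,-H)$ have fill-ins of positive scalar curvature, whose union is a smooth closed Riemannian manifold. If $n\le4$, or if $\Sigma$ embeds in $\R^n$, the fill-ins can be taken to have positive Ricci curvature.
\end{thm}

\begin{proof}
By Theorem \ref{thm-closed}, it suffices to embed $\Sigma$ as a separating hypersurface in a closed manifold admitting the required curvature. If $\Sigma$ embeds in $\R^n$, as it does when $n=3$, use $S^n$.

If $n=4$, then $\Sigma$ bounds a $4$-ball with $2$-handles attached. Its double is $S^4$ or a connected sum of $S^2$-bundles over $S^2$ \cite[Chapter 5]{GS}. These manifolds admit positive Ricci curvature by Sha and Yang \cite{ShaYang}.

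If $n\ge5$, surgery on interior circles gives a simply connected $\Omega$ with $\p\Omega=\Sigma$. Its double is simply connected. Either it is not spin, or it is the spin boundary of $\Omega\times[0,1]$. In both cases it admits positive scalar curvature by Gromov and Lawson \cite{GL}.
\end{proof}

The control of Ricci curvature also rules out horizons, which makes Theorem \ref{thm-main} applicable to quasi-local mass.

\begin{thm} \label{thm-mass}
Suppose the closed manifold $\Sigma^{n-1}$ embeds in $\R^n$, and let $\gamma$ be any metric on $\Sigma$. For every small $m>0$, $(\Sigma,\gamma)$ embeds isometrically in a manifold $(\R^n,g)$ which has nonnegative scalar curvature, is Schwarzschild of mass $m$ outside the unit ball, and contains no closed minimal hypersurface.
\end{thm}

\begin{proof}
Let $g_E$ be the Euclidean metric. Take a smooth positive function $\psi$ with $\Delta\psi<0$ for $|y|<1$ and $\psi=|y|^{2-n}$ for $|y|\ge1$. Let $g_0=(1+\frac m2\psi)^{4/(n-2)}g_E$. Apply Theorem \ref{thm-main} to a strictly short embedding in $U=\{|y|<\frac12\}$, with $\ve<m$ so small that the scalar curvature stays positive in $U$. The resulting metric satisfies $|g-g_E|\le Cm$ and $\Ric(g)\ge-Cm\,g$.

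Suppose $\Sigma'$ is a closed minimal hypersurface. For small $m$, the coordinate spheres of radius at least $1$ are strictly mean convex, so $\Sigma'$ lies in the unit ball. By the Riccati inequality, along each normal geodesic up to its cut point, the level sets of the distance from $\Sigma'$ have mean curvature at most $C\sqrt m$. Hence the volume $v(s)$ of the $s$-neighborhood of $\Sigma'$ satisfies
$$ v(s)\le s\,e^{C\sqrt m\,s}\,v(1)\qquad(s\ge1). $$
Since $g$ is close to $g_E$, we also have $v(1)\le C$, and $v(s)\ge cs^n$ for $s\ge4$. For a fixed large $s$ and all small $m$, these inequalities are incompatible.
\end{proof}

Recall that Bartnik \cite{Bartnik89} defined the mass of a $3$-dimensional region as the infimum of the ADM masses of asymptotically flat NNSC manifolds without horizons which contain it. By Theorem \ref{thm-mass}, every metric on a closed connected orientable surface bounds regions of arbitrarily small Bartnik mass.

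\vspace{.1cm}

We end with the limits of these results. Two-sidedness enters through the function $z$ and the distinction between the peaks and the valleys of the zigzag, and we do not know if it is needed. Our construction gives no control on the sign of $H$, so it does not decide Miao's question for non-spin fill-ins. Finally, for $n\ge4$, the Gauss equation argument at the start of this note shows that Theorems \ref{thm-closed} and \ref{thm-main} fail for sectional curvature; see \cite{WZ} for obstructions involving intermediate Ricci curvatures. That argument says nothing about surfaces.

\vspace{.2cm}

\noindent {\bf Question 2.}
{\sl Is every metric on $S^2$ induced by an embedding in a $3$-sphere of positive sectional curvature?}

\end{document}
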